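\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\y}{\mathbf y}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\langle}
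\newcommand{\ra}{\rangle}

\begin{document}

\title[Mean field games with a generic common noise]{Mean Field Games with a Generic Common Noise: Well-posedness without Monotonicity or Idiosyncratic Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mean field games with non-separable Hamiltonians on the torus of dimension $d\ge2$. The common noise is a finite dimensional Brownian motion, possibly scalar, acting through a continuous volatility $\sigma(t,x)$. We prove that well-posedness is a generic property of $\sigma$. For $\sigma$ in a dense $G_\delta$ set, every game with smooth data and a diffuse initial law has exactly one equilibrium flow. This flow is adapted to the common noise and generated by a Markov feedback. It is the limit of the viscous equilibria and, for first order games, of the open-loop Nash equilibria of the $N$-player games. The horizon is arbitrary, and we assume no monotonicity, no convexity in the state and no idiosyncratic noise.
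\end{abstract}

\maketitle

\section{Introduction}

Let $T>0$ be arbitrary, let $d\ge2$ and $n\ge1$, and let $\cP$ be the set of probability measures on the torus $\T^d$. The games studied here are described by a Hamiltonian and a terminal cost,
\[
H:\T^d\times\cP\times\R^d\to\R,\qquad G:\T^d\times\cP\to\R,
\]
a viscosity $\nu\ge0$, and a continuous matrix field $\sigma:[0,T]\times\T^d\to\R^{d\times n}$. A player who uses the control $\alpha$ moves according to
\begin{equation}\label{state}
dX_t=\alpha_t\,dt+\sqrt\nu\,dB_t+\sigma(t,X_t)\,dB^0_t .
\end{equation}
The Brownian motion $B$ is private, while the $n$-dimensional Brownian motion $B^0$ is shared by all players. With $Q(t,x,y):=\sigma(t,x)\sigma(t,y)^\top$, the master equation for the equilibrium value $V(t,x,\mu)$ is
\begin{equation}\label{master}
-\pa_tV-\tfrac12\big(\nu I+Q(t,x,x)\big):\pa_{xx}V+H(x,\mu,\pa_xV)-\mathcal NV=0,\qquad V(T,\cdot,\cdot)=G,
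\end{equation}
where
\begin{align*}
\mathcal NV:={}&\int\Big[\tfrac12\big(\nu I+Q(t,y,y)\big):\pa_y\pa_\mu V+Q(t,x,y):\pa_x\pa_\mu V-\pa_\mu V\cdot\pa_pH\big(y,\mu,\pa_xV(t,y,\mu)\big)\Big]\mu(dy)\\
&+\tfrac12\iint Q(t,y,z):\pa_{\mu\mu}V\,\mu(dy)\mu(dz).
\end{align*}

Mean field games go back to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}; see \cite{CDLL,CD} for the master equation. In the presence of a common noise, weak equilibria exist under mild conditions \cite{CDL,CSS}, and they describe the limits of open-loop $N$-player equilibria \cite{Lac}. Uniqueness on long horizons is usually obtained from a sign condition on the data. For separable Hamiltonians this is the Lasry--Lions monotonicity condition. Gangbo, M\'esz\'aros, Mou and Zhang \cite{GMMZ} found a displacement monotonicity condition that applies to non-separable Hamiltonians. Under it they solved \eqref{master} globally on $\R^d$, with $\nu=1$ and $\sigma=\beta I$. Their theorem was extended to $\nu=0$ in \cite{BMM}, and anti-monotone data were treated in \cite{MZ}. These conditions are restrictive. For instance, displacement monotonicity forces $G$ to be convex in $x$. Yet they cannot just be discarded, since without common noise there are open sets of games with several equilibria \cite{BN}.

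It has long been hoped that a common noise could take the place of monotonicity. This was confirmed for linear-quadratic games in \cite{Fog} and for finite state games in \cite{BCCD}. Delarue \cite{Del} obtained uniqueness with an infinite dimensional noise on the labels of the players, at the price of the mean field structure. The closest work to ours is that of Delarue and Ouknine \cite{DO}. They keep the mean field structure and prove uniqueness for first order games in dimension one, with $H=|p|^2/2-f$ and costs convex in $x$, by forcing the population with a reflected stochastic heat equation. In the published results known to us, either the population evolves in a finite dimensional set or the noise is infinite dimensional and specially built.

We show that the ordinary noise in \eqref{state} already suffices, and that it typically does. Our main result, Theorem \ref{thm-main}, reads as follows.

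\begin{quote}\it
There is a dense $G_\delta$ set of continuous volatilities $\sigma$ for which every game with smooth data, any $\nu\ge0$ and a diffuse initial law has a unique equilibrium flow. This flow is a function of the past of $B^0$, and the equilibrium control is a Markov feedback.
\end{quote}

The set depends on neither $H$, $G$ nor $\nu$. It contains arbitrarily small volatilities, and when $n=d$ it contains volatilities arbitrarily close to $\beta I$. One scalar Brownian motion is enough. The admissible initial laws include all laws of finite entropy, and the admissible Hamiltonians include nonlocal congestion models. The case $\nu=0$ is the most delicate, because without noise the individual control problem develops shocks even when there is no interaction. For our volatilities \eqref{state} is pathwise well-posed, so the roughness of $\sigma$ does not bring a private noise back into the dynamics. We also obtain the vanishing viscosity limit and the convergence of the $N$-player game.

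As in \cite{GMMZ}, everything rests on an a priori Lipschitz bound in the measure variable, but its origin is different. We first regularize \eqref{master} by a small viscosity and a small common noise that excites the Fourier modes $|k|\le M$ with the weights of a Sobolev space $H^m$. The viscosity gains just enough regularity for the equilibrium drift to belong to $H^m$. The transport term in $\mathcal N$ is then, up to a small tail, a bounded combination of derivatives along the noise. A Bernstein argument yields approximate classical solutions with
\begin{equation}\label{key}
\|\pa_\mu V(t,\cdot,\mu,y)\|_{H^{m+1}}\le C,
\end{equation}
where $C$ is independent of $M$ and of the accuracy. Next, we show that a single Brownian motion with a rapidly oscillating volatility imitates both regularizations. The imitation of the viscosity works only for players who are apart, and we prove that in dimension $d\ge2$ no strategy of bounded energy can bring two players together with significant probability. Finally, \eqref{key} and a verification argument confine all approximate equilibria to a small neighborhood of one flow. This persists for nearby volatilities, and Baire's theorem concludes.

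Several ideas are borrowed. Generic uniqueness for differential equations is due to Orlicz \cite{Orl}, and Lemma \ref{lem-sde} adapts its stochastic versions \cite{BMO,MBKM}. In those works density is immediate, because Lipschitz coefficients are well-posed; here density is the whole difficulty. Absorbing a drift into a spatially colored common noise was used for McKean--Vlasov equations by Marx \cite{Marx}. That high frequency transport noise acts like a viscosity was shown by Galeati \cite{Gal}; see also \cite{FGL}. Lemma \ref{lem-coer} is modeled on the energy inequality for backward SPDEs \cite{MY}, and functions of the form $\int v\,d\mu^{\otimes M}$ are used in \cite{CDJS}.

The theorem has limits. We obtain $V$ as the decoupling field of the game and as a uniform limit of approximate classical solutions of regularized master equations, but we do not show that it is differentiable. We do not treat $d=1$ or initial laws with atoms, and we do not decide whether $\sigma$ has to be rough in $x$ when $\nu=0$.

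Section \ref{s2} describes the setting and Section \ref{s3} states the assumptions. In Section \ref{s4} we prove \eqref{key}. Section \ref{s5} constructs the oscillating noise, and Section \ref{s6} establishes the stability of approximate equilibria. The main theorem is proved in Section \ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We take $\T^d=(\R/2\pi\mathbb Z)^d$ with the normalized Lebesgue measure and write $|x-y|$ for its distance. Processes are lifted to $\R^d$ when convenient. The space $\cP$ carries the Wasserstein distance $W_1$, and $\Theta:=[0,T]\times\T^d\times\cP$. We let $\mathscr S:=C([0,T]\times\T^d;\R^{d\times n})$, with the supremum norm.

With $\la k\ra:=(1+|k|^2)^{1/2}$, the norm of $H^r(\T^d)$ is $\|u\|_r^2:=\sum_k\la k\ra^{2r}|\hat u(k)|^2$ and its inner product is $\la\cdot,\cdot\ra_r$. Throughout, $m:=3d$. Mollifying a $1$-Lipschitz test function at scale $h$ gives $W_1(\mu,\mu')\le C(h+h^{1-2d}\|\mu-\mu'\|_{-2d})$, and hence
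\begin{equation}\label{interp}
W_1(\mu,\mu')\le C\|\mu-\mu'\|_{-2d}^{1/(2d)}.
\end{equation}

We fix a positive function $\varpi$ on $(0,1]$ with $\varpi(r)\to0$ as $r\to0$, and set
\[
\cP_K:=\big\{\mu:\ \mu(\{y:|y-x|<r\})\le K\varpi(r)\text{ for all }x\in\T^d,\ r\in(0,1]\big\},\qquad\cP_*:=\bigcup_{K\in\mathbb N}\cP_K .
\]
If $\varpi(r)=1/\log(e/r)$, then $\cP_*$ contains every measure of finite entropy and every measure satisfying a Frostman bound of positive exponent. Any given atomless measure lies in $\cP_*$ for a suitable $\varpi$.

\subsection{The probabilistic setting}
We allow both public and private randomization, as in \cite{CDL}.

\begin{defn}\label{def-setting}
A \emph{setting} on $[t_0,T]$ is a probability space with complete filtrations $\mathbb G\subset\mathbb F$, an $\mathbb F$-Brownian motion $(B^0,B)$ in $\R^n\times\R^d$ started at time $t_0$, and a $\T^d$-valued, $\cF_{t_0}$-measurable $\xi$, such that:
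\begin{enumerate}
\item[(i)] $B^0$ is $\mathbb G$-adapted, and $\cF_t$ and $\cG_T$ are conditionally independent given $\cG_t$;
\item[(ii)] $B$ is a Brownian motion for $(\cF_t\vee\cG_T)_t$, and $\xi$ is independent of $\cG_T$.
\end{enumerate}
\end{defn}

We write $\cL_\xi$ for the law of $\xi$, and $\E^0$, $\cL^0$ for expectation and law conditional on $\cG_T$. If $X$ is continuous and $\mathbb F$-adapted, then $\cL^0(X_t)$ has a continuous $\mathbb G$-adapted version.

We shall use \emph{copies} of $B$ and of other adapted processes. Given $\cG_T$, the copies are independent of each other and of $\cF_T$, and have the conditional law of the originals. They live on an extension of the space. Conditioning on $\cG_T$ and using (i) and (ii), one sees that $B^0$, $B$ and the copies of $B$ form a Brownian motion in the extended filtration. The copies satisfy the same equations as the originals, with the same $B^0$.

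\subsection{The state equation}
Let $\Sigma_0$ be the set of $\sigma\in\mathscr S$ with the following property. For every $k\in\mathbb N$ there are $\ell\ge1$ and $\sigma'\in\mathscr S$, $\ell$-Lipschitz in $x$, such that $\|\sigma-\sigma'\|_\infty<e^{-k\ell^2}$. This is a dense $G_\delta$ set that contains all Lipschitz volatilities. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem-sde}
Let $\sigma\in\Sigma_0$ and $\nu\ge0$. Let $b_t(x,\mu)$ be progressively measurable, Lipschitz in $(x,\mu)$ with a deterministic constant, and such that $\E\int\sup|b_t|^2dt<\infty$. In any setting and for any $\cF_{t_0}$-measurable initial value, the equation
\[
dX_t=b_t\big(X_t,\cL^0(X_t)\big)dt+\sqrt\nu\,dB_t+\sigma(t,X_t)\,dB^0_t
\]
has a unique adapted solution. If $b$ is deterministic and $X_{t_0}=\xi$, then $\cL^0(X_t)$ is a Borel function of $B^0|_{[t_0,t]}$. This function and the law of $(X,B^0,B)$ depend on the setting only through $\cL_\xi$.
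\end{lem}

\subsection{The mean field game}
Let $\sigma\in\Sigma_0$ and $L(x,\mu,a):=\sup_p[-a\cdot p-H(x,\mu,p)]$. A \emph{control} is an $\mathbb F$-progressive process $\alpha$ whose \emph{energy} $\E\int_{t_0}^T|\alpha_t|^2dt$ is finite. Given a $\mathbb G$-adapted flow $\mu$, its cost is
\[
J(\xi,\alpha;\mu):=\E\Big[\int_{t_0}^TL(X_t,\mu_t,\alpha_t)\,dt+G(X_T,\mu_T)\Big],
\]
where $X$ solves \eqref{state} with $X_{t_0}=\xi$. We define $J(x,\alpha;\mu)$ in the same way for a deterministic starting point $x$.

\begin{defn}
Let $\delta\ge0$. A \emph{$\delta$-equilibrium} from $(t_0,\cL_\xi)$ is a setting together with a control $\alpha$, whose state $X$ and flow $\mu_t:=\cL^0(X_t)$ satisfy
\[
J(\xi,\alpha;\mu)\le J(\xi,\alpha';\mu)+\delta\quad\text{for every control }\alpha'.
\]
An \emph{equilibrium} is a $0$-equilibrium.
\end{defn}

\section{The assumptions on the data}\label{s3}

\begin{assum}\label{assum}
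The triple $(\nu,H,G)$ belongs to $\mathscr D_K$ for some $K\in\mathbb N$. This means that $0\le\nu\le K$ and that, for all $\mu,\mu'\in\cP$:
\begin{enumerate}
\item[(i)] $\|G(\cdot,\mu)\|_{C^{m+2}}\le K$ and $\|G(\cdot,\mu)-G(\cdot,\mu')\|_{C^{m+2}}\le KW_1(\mu,\mu')$;
\item[(ii)] for every $R\ge1$, the same bounds hold for $H(\cdot,\mu,\cdot)$ on $\T^d\times\{|p|\le R\}$, with $KR^K$ in place of $K$;
\item[(iii)] $K^{-1}I\le\pa_{pp}H\le KI$, $|\pa_xH|\le K(1+|p|^2)$, and
\[
|H(x,\mu,p)-H(x,\mu',p)|\le K(1+|p|^2)W_1(\mu,\mu').
\]
\end{enumerate}
\end{assum}

No sign condition is imposed on the dependence on $x$ or $\mu$. An example is the congestion Hamiltonian
\[
H(x,\mu,p)=\frac{|p|^2}{2(1+\varphi*\mu(x))^a}-F(x,\mu),
\]
with $\varphi\ge0$ smooth, $a\in\R$, and any $F$ as in (i).

By convex duality, $L$ is continuous, convex in $a$, and
\begin{equation}\label{fenchel}
L(x,\mu,a)+a\cdot p+H(x,\mu,p)\ge\tfrac1{2K}\big|a+\pa_pH(x,\mu,p)\big|^2 ,
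\end{equation}
where the left side vanishes if $a=-\pa_pH(x,\mu,p)$. With $C_K$ depending only on $K$ and $d$, we also have
\begin{equation}\label{Lbounds}
\tfrac{|a|^2}{4K}-C_K\le L\le C_K(1+|a|^2),\qquad|L(x,\mu,a)-L(x,\mu',a)|\le C_K(1+|a|^2)W_1(\mu,\mu').
\end{equation}
Comparison with the control $0$ shows that every control within $1$ of the optimal cost has energy at most a constant $A_K$. This constant does not depend on $\sigma$, $\nu$, the flow or the starting point.

\section{The uniform Lipschitz continuity of the regularized solution}\label{s4}

In Sections \ref{s4} and \ref{s5} we fix $K$, a smooth $\sigma^0\in\mathscr S$ and $\gamma,\kappa\in(0,1)$, and put $\hat\nu:=\nu+\gamma$. The constants $c,C>0$ depend only on $d,n,T,K,\sigma^0,\gamma,\kappa$. In particular they do not depend on the integer $M$ below.

Let $(f_j)$ be the orthonormal basis of $H^m(\T^d;\R^d)$ consisting of the coordinate vectors $\mathbf e_a$ and the fields $\sqrt2\la k\ra^{-m}\cos(k\cdot x)\mathbf e_a$, $\sqrt2\la k\ra^{-m}\sin(k\cdot x)\mathbf e_a$, with $k\ne0$ taken up to sign. Since $m=3d$,
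\begin{equation}\label{sumf}
\sum_j\|f_j\|_{C^1}+\sum_j\|f_j\|_{C^{2d}}^2<\infty .
\end{equation}
Let $J_M$ index the elements with $|k|\le M$, and let $\Pi_M$ be the orthogonal projection onto their span. The letter $\zeta$ will run over the $n$ columns of $\sigma^0$ and the fields $\kappa f_j$, $j\in J_M$. We set
\[
Q^M(t,x,y):=\sum_\zeta\zeta(t,x)\otimes\zeta(t,y),
\]
and, for a function of any number of points $x_i\in\T^d$,
\[
\cA\phi:=\frac{\hat\nu}2\sum_i\Delta_{x_i}\phi+\frac12\sum_{i,i'}Q^M(t,x_i,x_{i'}):\pa_{x_i}\pa_{x_{i'}}\phi .
\]

The fields $f_j$ are not bounded in $H^{m+1}$ as $M\to\infty$. The following energy inequality nevertheless holds in that space.

\begin{lem}\label{lem-coer}
There is $C_*=C_*(d)$ such that the following holds if $8C_*^2\kappa^2\le\gamma$. For smooth functions $u$ and $z=(z_\zeta)$ on $\T^d$, put
\[
\cB(u,z):=\tfrac12\big(\hat\nu I+Q^M(t,x,x)\big):\pa_{xx}u+\sum_\zeta\zeta\cdot\pa_xz_\zeta .
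\]
Then
\[
\sum_\zeta\|z_\zeta\|_{m+1}^2-2\la u,\cB(u,z)\ra_{m+1}\ge c\Big(\|u\|_{m+2}^2+\sum_\zeta\|z_\zeta\|_{m+1}^2\Big)-C\|u\|_{m+1}^2 .
\]
\end{lem}

\begin{proof}
The $l$-th Fourier coefficient of $\sum_k\la k\ra^{-m}e^{ik\cdot x}g_k(x)$ is $\sum_k\la k\ra^{-m}\hat g_k(l-k)$. Its squared modulus is at most
\[
\Big(\sum_k\la k\ra^{-2m}\la l-k\ra^{-2m}\Big)\sum_k\la l-k\ra^{2m}|\hat g_k(l-k)|^2 ,
\]
and the first factor is at most $C(d)\la l\ra^{-2m}$. Multiplying by $\la l\ra^{2m}$ and summing over $l$ gives
\[
\Big\|\sum_jf_j\cdot\pa_xz_j\Big\|_m\le C_*\Big(\sum_j\|z_j\|_{m+1}^2\Big)^{1/2}.
\]
Since $|\la u,g\ra_{m+1}|\le\|u\|_{m+2}\|g\|_m$, it follows that
\[
2\Big|\Big\la u,\sum_j\kappa f_j\cdot\pa_xz_j\Big\ra_{m+1}\Big|\le\tfrac12\sum_j\|z_j\|_{m+1}^2+\tfrac\gamma4\|u\|_{m+2}^2 .
\]
The matrix $\sum_{j\in J_M}f_j(x)\otimes f_j(x)$ is a constant multiple of $I$. Together with $\hat\nu I$, it contributes at least $\gamma(\|u\|_{m+2}^2-\|u\|_{m+1}^2)$ to the left side.

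Now let $\zeta$ be a column of $\sigma^0$. Write $\|u\|_{m+1}^2=\sum_{|\beta|\le m+1}c_\beta\|\pa^\beta u\|_0^2$ with $c_\beta>0$. By the Leibniz rule and integration by parts, the terms containing $\zeta$ or $z_\zeta$ add up to
\[
\sum_\beta c_\beta\big\|\zeta\cdot\pa_x\pa^\beta u+\pa^\beta z_\zeta\big\|_0^2+O\big(\|u\|_{m+1}(\|u\|_{m+2}+\|z_\zeta\|_{m+1})\big).
\]
Use $|a+b|^2\ge\frac{\vartheta}{1+\vartheta}|b|^2-\vartheta|a|^2$, with $\vartheta$ so small that the total loss over the $n$ columns is at most $\frac\gamma4\|u\|_{m+2}^2$. Young's inequality absorbs the remainders.
\end{proof}

From now on $8C_*^2\kappa^2\le\gamma$. For a smooth function $v(t,x,\y)$, with $\y=(y_1,\dots,y_M)\in(\T^d)^M$, we define
\begin{equation}\label{Vdef}
V(t,x,\mu):=\int v(t,x,\y)\,\mu^{\otimes M}(d\y),\qquad\fb(t,x,\mu):=-\pa_pH\big(x,\mu,\pa_xV(t,x,\mu)\big).
\end{equation}
The derivative $\pa_\mu V(t,x,\mu,z)$ is the sum over $i$ of $\pa_{y_i}v$, evaluated at $y_i=z$ and integrated against $\mu$ in the other $y$-variables. We also set
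\[
\mathscr LV:=\pa_tV+\int\cA v\,d\mu^{\otimes M}-H(x,\mu,\pa_xV)+\int\pa_\mu V(t,x,\mu,z)\cdot\fb(t,z,\mu)\,\mu(dz).
\]
Thus $\mathscr LV=0$ is the master equation \eqref{master} with $(\hat\nu,Q^M)$ in place of $(\nu,Q)$.

\begin{thm}\label{thm-lip}
There are numbers $C_M$ and $\e_M\to0$ such that, for every $(\nu,H,G)\in\mathscr D_K$ and every $M$, one can find a smooth $v$ with $\|v\|_{C^3}\le C_M$ and
\begin{gather}
\|V(t,\cdot,\mu)\|_{m+1}+\|\pa_\mu V(t,\cdot,\mu,z)\|_{m+1}\le C,\label{Vbound}\\
|\mathscr LV|+|V(T,\cdot,\cdot)-G|\le\e_M .\label{residual}
\end{gather}
Moreover $\|\fb(t,\cdot,\mu)\|_m\le C$, and $\fb$ is $C$-Lipschitz in $(x,\mu)$.
\end{thm}

\begin{proof}
\emph{Step 1. Construction of $v$.} Let $\mu^\y:=\frac1M\sum_i\delta_{y_i}$. Mollify $H(x,\mu^\y,p)$ and $G(x,\mu^\y)$ at scale $1/M$ in each of the variables $x,y_i,p$. Multiply the first function by a smooth cutoff in $p$, equal to $1$ for $|p|\le R+1$ and to $0$ for $|p|\ge R+2$. The number $R\le C$ is fixed in Step 2. Call the results $H^M$ and $G^M$. Moving $y_i$ by $h$ moves $\mu^\y$ by at most $|h|/M$. So $H^M,G^M$ are bounded by $C$ in $C^{m+2}_{x,p}$, and $\pa_{y_i}H^M,\pa_{y_i}G^M$ are bounded there by $C/M$.

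We consider the equation
\begin{equation}\label{pde}
\begin{gathered}
\pa_tv+\cA v-H^M(x,\y,\pa_xv)+\sum_i(\Pi_Mb)(t,y_i,\y)\cdot\pa_{y_i}v=0,\qquad v(T)=G^M,\\
b(t,\cdot,\y):=-\pa_pH^M\big(\cdot,\y,\pa_xv(t,\cdot,\y)\big),
\end{gathered}
\end{equation}
where $\Pi_M$ acts on the middle variable of $b$. It is uniformly parabolic on a torus, and $H^M$ and $\Pi_Mb$ are bounded whatever $v$ is. Freeze $\pa_xv$ in these two terms. The $L^q$ estimates for linear equations \cite{LSU} bound the solution and its gradient in a H\"older norm, independently of the frozen function. Schauder's fixed point theorem gives a solution of \eqref{pde}. By the Schauder estimates it is smooth, with $\|v\|_{C^3}\le C_M$ uniformly over $\mathscr D_K$.

Put $Z_\zeta:=\sum_i\zeta(t,y_i)\cdot\pa_{y_i}$, $Z_j:=Z_{\kappa f_j}$ and $\theta_j(t,\y):=\kappa^{-1}\la b(t,\cdot,\y),f_j\ra_m$. The transport term in \eqref{pde} equals $\sum_{j\in J_M}\theta_jZ_jv$.

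\emph{Step 2. The bound on $q:=\pa_xv$.} The maximum principle gives $|v|\le C_0:=K(1+T)$. We work on the largest interval $[t_*,T]$ on which $|q|\le R+1$. There the cutoff is inactive, and the constants of this step do not depend on $R$. Let
\[
\mathcal K:=\pa_t+\cA-\pa_pH^M\cdot\pa_x+\sum_j\theta_jZ_j,\qquad\bar Z_\zeta:=Z_\zeta+\zeta(t,x)\cdot\pa_x,
\]
and $\Gamma_0(\phi):=\hat\nu|\pa_{(x,\y)}\phi|^2+\sum_\zeta|\bar Z_\zeta\phi|^2$. Strong convexity gives $\mathcal Kv=H^M-q\cdot\pa_pH^M\le C-|q|^2/(2K)$. Differentiating \eqref{pde} in $x$, we find
\[
\mathcal Kq^a=\pa_{x_a}H^M-\sum_{\zeta,a'}\pa_a\zeta^{a'}(t,x)\,\bar Z_\zeta q^{a'} .
\]
By \eqref{sumf} and Assumption \ref{assum}(iii), $\mathcal K|q|^2\ge\frac12\Gamma_0(q)-C(1+|q|^3)$.

Let $h(v):=(C_0+1+v)^{-1/3}$, so that $h'<0$ and $hh''=4h'^2$. The cross term in $\mathcal K(h|q|^2)$ is bounded by
\[
2|h'||q|\,\Gamma_0(q)^{1/2}\Gamma_0(v)^{1/2}\le\tfrac12h\,\Gamma_0(q)+\tfrac12h''|q|^2\Gamma_0(v).
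\]
Therefore
\[
\mathcal K(h|q|^2)\ge-C(1+|q|^3)+|h'||q|^2\big(|q|^2/(2K)-C\big)\ge-C .
\]
The maximum principle bounds $|q|$ by a constant, which we take as $R$. Then $t_*=0$.

\emph{Step 3. The Sobolev bound.} Let $\cA^\y$ be the operator $\cA$ in the variables $\y$ alone, and let $\cD:=\pa_t+\cA^\y+\sum_j\theta_jZ_j$. The coefficients of $\cD$ do not depend on $x$, and \eqref{pde} becomes
\[
\cD v+\cB(v,Zv)=H^M(x,\y,\pa_xv).
\]
All Sobolev norms are taken in $x$. For a smooth $\phi(t,x,\y)$ we have
\[
\cD\|\phi\|_{m+1}^2=2\la\phi,\cD\phi\ra_{m+1}+\Gamma(\phi),\qquad\Gamma(\phi):=\sum_\zeta\|Z_\zeta\phi\|_{m+1}^2+\hat\nu\|\pa_\y\phi\|_{m+1}^2 .
\]
Since $|\pa_xv|\le R$, Moser's inequality gives $\|H^M(\cdot,\y,\pa_xv)\|_m\le C(1+\|v\|_{m+1})$. By Lemma \ref{lem-coer}, the function $e(t,\y):=\|v\|_{m+1}^2$ satisfies $\cD e\ge c\,\Gamma(v)-C(1+e)$. The maximum principle yields
\begin{equation}\label{ebound}
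e\le C,\qquad\cD e\ge c\,\Gamma(v)-C,\qquad\|b\|_m\le C .
\end{equation}

\emph{Step 4. The derivative in $y_i$.} Fix $i$. Let $w^a:=\pa_{y_i^a}v$, $E:=M^{-2}+\sum_a\|w^a\|_{m+1}^2$ and $\Gamma(w):=\sum_a\Gamma(w^a)$. Differentiating \eqref{pde} gives $\cD w^a+\cB(w^a,Zw^a)=F_1^a+F_2^a$, where
\begin{align*}
F_1^a&=\pa_pH^M\cdot\pa_xw^a+\pa_{y_i^a}H^M-\sum_{\zeta,a'}\pa_a\zeta^{a'}(t,y_i)\,\zeta(t,x)\cdot\pa_xw^{a'},\\
F_2^a&=-\sum_{\zeta,a'}\pa_a\zeta^{a'}(t,y_i)\,Z_\zeta w^{a'}-\sum_j(\pa_{y_i^a}\theta_j)Z_jv-\pa_a(\Pi_Mb)(t,y_i,\y)\cdot w .
\end{align*}
In the last term $\pa_a$ acts on the middle variable.

The $f_j$ are orthonormal in $H^m$, so by \eqref{sumf} the field $\sum_\zeta\pa_a\zeta^{a'}(t,y_i)\zeta(t,\cdot)$ is bounded in $H^m$. Since $H^m$ is an algebra, $\|F_1^a\|_m\le C\sqrt E$. Next, $\pa_{y_i^a}b=-\pa_{pp}H^M\pa_xw^a-\pa_{y_i^a}\pa_pH^M$, so Bessel's inequality gives
\[
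\sum_j|\pa_{y_i^a}\theta_j|^2\le\kappa^{-2}\|\pa_{y_i^a}b\|_m^2\le CE .
\]
Also $\|\Pi_Mb\|_{C^1}\le C$ by \eqref{ebound}. Hence $\|F_2^a\|_{m+1}\le C\Gamma(w)^{1/2}+C(1+\Gamma(v)^{1/2})\sqrt E$. Lemma \ref{lem-coer} and Young's inequality now give
\begin{equation}\label{Eineq}
\cD E\ge c\,\Gamma(w)-C\big(1+\Gamma(v)^{1/2}\big)E .
\end{equation}

We have no pointwise bound on $\Gamma(v)$, but it appears with the good sign in \eqref{ebound}. Consider $(C_1+e)E$, where $C_1$ is a constant. The cross term in $\cD((C_1+e)E)$ is bounded by
\[
4\big(eE\,\Gamma(v)\Gamma(w)\big)^{1/2}\le\tfrac c2E\,\Gamma(v)+C\,\Gamma(w).
\]
Choose $C_1\ge1$ so large that the first term of \eqref{Eineq} absorbs $C\Gamma(w)$. The remaining $\frac c2E\,\Gamma(v)$ from \eqref{ebound} then absorbs the term in $\Gamma(v)^{1/2}E$. We obtain $\cD((C_1+e)E)\ge-C(C_1+e)E$. Since $E(T)\le CM^{-2}$, the maximum principle gives
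\begin{equation}\label{wbound}
\|\pa_{y_i}v\|_{m+1}\le C/M .
\end{equation}
Together with \eqref{ebound}, this proves \eqref{Vbound}. It also shows that $\mu\mapsto V(t,\cdot,\mu)\in H^{m+1}$ is $C$-Lipschitz, and the claims on $\fb$ follow.

\emph{Step 5. The residual.} Let
\[
D(\y):=M^{-1}+W_1(\mu^\y,\mu)+\|v(t,\cdot,\y)-V(t,\cdot,\mu)\|_{m+1}.
\]
Since $\|b-\Pi_Mb\|_\infty\le C\|b\|_m/M$, we have
\[
|H^M(x,\y,\pa_xv)-H(x,\mu,\pa_xV)|+\|\Pi_Mb(t,\cdot,\y)-\fb(t,\cdot,\mu)\|_\infty+|G^M(x,\y)-G(x,\mu)|\le CD(\y).
\]
Integrate \eqref{pde} against $\mu^{\otimes M}$ and use $\sum_i|\pa_{y_i}v|\le C$. The left side of \eqref{residual} is then at most $C\int D\,d\mu^{\otimes M}$. The mean of $W_1(\mu^\y,\mu)$ tends to $0$ uniformly in $\mu$. By \eqref{wbound} and the Efron--Stein inequality, the mean square of the last term of $D$ is at most $C/M$.
\end{proof}

\section{The oscillating common noise}\label{s5}

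We now imitate the generator $\cA$ by perturbing one column of $\sigma^0$. Let $\mathbf e^0$ be the first basis vector of $\R^n$, and let $\mathbf u=((u_j)_{j\in J_M},u',u'')$ range over $\T^{|J_M|}\times\T^d\times\T^d$. For $\lambda>0$ define
\begin{align*}
S^\flat(t,x,\mathbf u)&:=\sigma^0(t,x)+\sqrt2\,\kappa\sum_{j\in J_M}\cos(u_j)\,f_j(x)\otimes\mathbf e^0,\\
S^\lambda(t,x,\mathbf u)&:=S^\flat(t,x,\mathbf u)+\sqrt{2\gamma}\sum_{a=1}^d\cos\Big(u'_a+\lambda\sum_{i=1}^d\cos(x_i+u''_i)\Big)\mathbf e_a\otimes\mathbf e^0 .
\end{align*}
Averaging over $\mathbf u$, and omitting $t$, we find
\begin{equation}\label{avg}
\begin{gathered}
\int S^\flat(x)S^\flat(y)^\top d\mathbf u=\int S^\lambda(x)S^\flat(y)^\top d\mathbf u=Q^M(x,y),\\
\int S^\lambda(x)S^\lambda(y)^\top d\mathbf u=Q^M(x,y)+\gamma\,q_\lambda(x-y)I .
\end{gathered}
\end{equation}
Here $q_\lambda(z)=\prod_i\mathrm J_0(2\lambda\sin(z_i/2))$, where $\mathrm J_0$ is the Bessel function. Thus $q_\lambda(0)=1$, $|q_\lambda|\le1$, and $q_\lambda\to0$ uniformly outside any neighborhood of $0$ as $\lambda\to\infty$.

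Fix a vector $\mathbf h$ with rationally independent entries. For $\tau>0$ set
\[
\sigma^*(t,x):=S^\lambda(t,x,t\mathbf h/\tau),\qquad\sigma^\flat(t,x):=S^\flat(t,x,t\mathbf h/\tau).
\]
By \eqref{sumf}, $\sigma^\flat$ is $C$-Lipschitz in $x$, and for all $M,\lambda,\tau$,
\begin{equation}\label{close}
\|\sigma^*-\sigma^0\|_\infty\le C(d)(\kappa+\sqrt\gamma).
\end{equation}

Let $\delta\in(0,1)$, $\|\sigma-\sigma^*\|_\infty\le\delta$, and $\nu'\ge0$ with $|\nu'-\nu|\le\delta$. A \emph{true particle} is a solution of \eqref{state} with coefficients $(\nu',\sigma)$. A \emph{model particle} is a solution with coefficients $(\hat\nu,\sigma^\flat)$. A \emph{system} is a finite family $\mathbf X=(X^i)$ of true or model particles on $[t_0,T]$, with controls $\alpha^i$, such that $B^0$ and the private noises $B^i$ form a Brownian motion in a common filtration.

\begin{prop}\label{prop-ito}
Let $M,l\in\mathbb N$, $A>0$, $\fp\in(0,1)$ and $r\in(0,\frac1{10})$. There exist $\lambda,\tau,\delta>0$ with the following property, for all $\nu\in[0,K]$ and all $t_0$. Consider a system of at most $l$ particles, with energies at most $A$, such that
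\begin{equation}\label{spread}
\PP\big(|X^i_{t_0}-X^{i'}_{t_0}|\le r\big)\le\fp\quad\text{for }i\ne i' .
\end{equation}
Then for every $\phi\in C^3$,
\begin{equation}\label{ito}
\phi(t,\mathbf X_t)=\phi(t_0,\mathbf X_{t_0})+\int_{t_0}^t\Big(\pa_t+\cA+\sum_i\alpha^i_s\cdot\pa_{x_i}\Big)\phi(s,\mathbf X_s)\,ds+\mathcal M_t+\mathcal R_t .
\end{equation}
Here $\mathcal M$ is a martingale and $\E\sup_t|\mathcal R_t|\le C(l,d,T)\,\fp\,\|\phi\|_{C^3}$.
\end{prop}

\begin{proof}
\emph{Step 1. Averaging in time.} Fix $\lambda$ and let $\|\phi\|_{C^3}\le1$. In It\^o's formula, replacing $(\nu',\sigma)$ by $(\nu,\sigma^*)$ in the second order term costs $O(\delta)$. That term then has the form $\int F(s,\mathbf X_s,s\mathbf h/\tau)\,ds$, where $F$ is bounded and Lipschitz uniformly in $\tau$ and $\phi$. Also $\E|\mathbf X_s-\mathbf X_{s'}|\le C_{l,A}|s-s'|^{1/2}$.

Divide $[t_0,T]$ into intervals of length $h$, and freeze $(s,\mathbf X_s)$ on each of them. This costs $O(\sqrt h)$. The linear flow with frequency $\mathbf h$ is uniquely ergodic. So on each interval the time average of the frozen function tends to its $\mathbf u$-average as $\tau\to0$, uniformly over all our choices. By \eqref{avg}, formula \eqref{ito} therefore holds with
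\begin{equation}\label{R}
\mathcal R_t=\frac\gamma2\sum_{i\ne i'\text{ true}}\int_{t_0}^tq_\lambda(X^i_s-X^{i'}_s)\,\mathrm{tr}(\pa_{x_i}\pa_{x_{i'}}\phi)\,ds+\mathcal R'_t .
\end{equation}
For fixed $\lambda$, $\E\sup_t|\mathcal R'_t|\to0$ uniformly as $\tau,\delta\to0$.

\emph{Step 2. True particles stay apart.} Let $f\ge0$ be smooth on $\T^d\setminus\{0\}$, with $f(z)=\log\log(1/|z|)$ for $|z|\le\frac1{10}$. Near $0$,
\[
\Delta f=-\frac{d-2}{|z|^2\log(1/|z|)}-|\nabla f|^2 .
\]
Since $d\ge2$, we have $\Delta f\le C-|\nabla f|^2$ and $|z|^2|\nabla^2f|\le C$ on $\T^d\setminus\{0\}$.

Let $r_1<r$, to be chosen, and take $\lambda$ so that $|q_\lambda(z)|\le\min(\fp,\frac12)$ for $|z|\ge r_1$. For two true particles put $z_t:=X^i_t-X^{i'}_t$. Apply Step 1 to a smooth function equal to $f(x_i-x_{i'})$ where $|x_i-x_{i'}|\ge r_1$. Take $\tau,\delta$ so small that the corresponding $\mathcal R'$ satisfies $\E\sup|\mathcal R'|\le1$. While $|z_t|\ge r_1$, the drift, including the first term of \eqref{R}, is
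\[
\big(\nu+\gamma(1-q_\lambda)\big)\Delta f+\tfrac12\sum_\zeta\big(\zeta(X^i)-\zeta(X^{i'})\big)^{\otimes2}:\nabla^2f+(\alpha^i-\alpha^{i'})\cdot\nabla f\le C+\frac{|\alpha^i-\alpha^{i'}|^2}{2\gamma}.
\]
On the event $\{|z_{t_0}|>r\}$, stop when $|z_t|$ reaches $r_1$. This gives
\[
\PP\Big(\min_t|z_t|\le r_1\Big)\le\fp+\frac{\max_{|z|\ge r}f+C(1+A)}{\log\log(1/r_1)} .
\]
Choose $r_1$ so that the right side is at most $2\fp$. Then $\E\int|q_\lambda(z_s)|\,ds\le3T\fp$. Decreasing $\tau$ and $\delta$ further, we conclude by \eqref{R}.
\end{proof}

\section{The stability of approximate equilibria}\label{s6}

\begin{thm}\label{thm-stab}
Let $K\in\mathbb N$, $\e\in(0,1)$, and let $\sigma^0\in\mathscr S$ be smooth. There are $\sigma^*\in\mathscr S$, with $\|\sigma^*-\sigma^0\|_\infty\le\e$, and $\delta\in(0,\e)$ with the following property. To each $(\nu,H,G)\in\mathscr D_K$ correspond functions $V,\fb$ as in Theorem \ref{thm-lip}. To each $t_0\in[0,T]$ and $\mu_0\in\cP_K$ correspond, in addition, Borel functions $\Phi_t$ of $B^0|_{[t_0,t]}$ with values in $\cP$. Suppose that
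\[
\sigma\in\Sigma_0,\quad\|\sigma-\sigma^*\|_\infty<\delta,\quad\nu'\ge0,\quad|\nu'-\nu|\le\delta,
\]
and take any setting with $W_1(\cL_\xi,\mu_0)\le\delta$. Then, for the game with data $(\sigma,\nu',H,G)$:
\begin{enumerate}
\item[(i)] The solution of the McKean--Vlasov equation with drift $\fb$ is an $\e$-equilibrium.
\item[(ii)] Every $\delta$-equilibrium satisfies
\[
\E\int_{t_0}^T|\alpha_t-\fb(t,X_t,\mu_t)|^2dt\le\e,\qquad\sup_t\E\,W_1\big(\mu_t,\Phi_t(B^0)\big)\le\e .
\]
\item[(iii)] Every $\delta$-equilibrium satisfies, for all $t$ and $x$,
\begin{gather*}
\E\Big|V(t,X_t,\mu_t)-\E\Big[\int_t^TL(X_s,\mu_s,\alpha_s)\,ds+G(X_T,\mu_T)\,\Big|\,\cF_t\Big]\Big|\le\e,\\
\big|V(t_0,x,\cL_\xi)-\inf_{\alpha'}J(x,\alpha';\mu)\big|\le\e .
\end{gather*}
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 0. The parameters.} Choose $\gamma,\kappa$ with $8C_*^2\kappa^2\le\gamma$ and with the right side of \eqref{close} at most $\e$. This fixes the constants $C$. Let $A:=A_K+TC^2$, where $C$ bounds $|\fb|$. Let $\eta\in(0,\e)$ be a number that will depend only on $\e$ and the constants $C$. Define
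\[
\Psi(z):=\sum_k\la k\ra^{-4d}e^{ik\cdot z}\in C^3(\T^d).
\]

Choose $M$ with $\e_M\le\eta$, and let $l:=M+1$. Choose $\fp$ so that the bound on $\mathcal R$ in Proposition \ref{prop-ito} is at most $\eta$, both for $\phi=v$ and for $\phi=\Psi(x_1-x_2)$. Choose $r$ with $K\varpi(3r)\le\fp/2$. Take $\lambda,\tau,\delta$ from Proposition \ref{prop-ito}, and decrease $\delta$ so that $\delta\le\min(\eta,\fp r/2)$. Then, for every $x$,
\[
\PP(|\xi-x|\le r)\le K\varpi(3r)+\delta/r\le\fp .
\]
Distinct copies of $\xi$ are independent, so \eqref{spread} holds for all the systems used below.

In Steps 1 and 2, $(X,\alpha)$ is any true particle started from $\xi$ with energy at most $A$. We write
\[
\mu_t:=\cL^0(X_t),\qquad\beta_t:=\fb(t,\cdot,\mu_t),\qquad\Delta_t:=\E|\alpha_t-\beta_t(X_t)|^2 .
\]

\emph{Step 1. A verification identity.} With $p=\pa_xV(t,x,\mu_t)$, set
\begin{align*}
\Lambda_t(x,a)&:=L(x,\mu_t,a)+a\cdot p+H(x,\mu_t,p),\\
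R_t(x)&:=\E^0\big[\pa_\mu V(t,x,\mu_t,X_t)\cdot(\alpha_t-\beta_t(X_t))\big].
\end{align*}
By \eqref{fenchel} and \eqref{Vbound},
\begin{equation}\label{LR}
\Lambda_t(x,a)\ge\tfrac1{2K}|a-\beta_t(x)|^2,\qquad\Lambda_t(x,\beta_t(x))=0,\qquad\E\|R_t\|_{m+1}^2\le C\Delta_t .
\end{equation}

Let $(X',\alpha')$ be a true particle in the same setting, started from $\xi$ or from a deterministic point, with energy at most $A$. Apply \eqref{ito} to $v(t,X'_t,X^1_t,\dots,X^M_t)$, where the $X^i$ are copies of $X$. Conditioning on $\cF_T$ averages over the copies and turns $v$ into $V$. The drift becomes
\[
\mathscr LV+H(X',\mu,\pa_xV)+\alpha'\cdot\pa_xV+R(X').
\]
Using \eqref{residual}, we get for every $t_1\in[t_0,T]$
\begin{multline}\label{verif}
\E\Big[\int_{t_1}^TL(X'_t,\mu_t,\alpha'_t)\,dt+G(X'_T,\mu_T)\,\Big|\,\cF_{t_1}\Big]\\
=V(t_1,X'_{t_1},\mu_{t_1})+\E\Big[\int_{t_1}^T\big(\Lambda_t(X'_t,\alpha'_t)+R_t(X'_t)\big)dt\,\Big|\,\cF_{t_1}\Big]+O(\eta).
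\end{multline}
The last term is bounded by $C\eta$ in $L^1$.

If $X$ solves the McKean--Vlasov equation with drift $\fb$, then $R=0$ and $\Lambda_t(X_t,\alpha_t)=0$. So \eqref{verif} gives $J(\xi,\alpha;\mu)\le J(\xi,\alpha';\mu)+C\eta$ for every $\alpha'$ of energy at most $A$. Controls of larger energy do not affect the infimum. This proves (i) for small $\eta$.

\emph{Step 2. Stability of the conditional laws.} Let $X'$ be a true or model particle started from $\xi$, with energy at most $A$. Assume that $X'_{t_1}=X_{t_1}$ and that $\alpha'_t=\beta_t(X'_t)$ for $t\ge t_1$. Put $\rho_t:=\mu_t-\cL^0(X'_t)$. We claim that
\begin{equation}\label{fwd}
\E\|\rho_t\|_{-2d}^2\le C\Big(\int_{t_1}^t\Delta_s\,ds+\eta\Big),\qquad t\ge t_1 .
\end{equation}
If $(\tilde X,\tilde X')$ is a copy of $(X,X')$, then
\[
\E\|\rho_t\|_{-2d}^2=\E\big[\Psi(X_t-\tilde X_t)-2\Psi(X_t-\tilde X'_t)+\Psi(X'_t-\tilde X'_t)\big].
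\]
Apply \eqref{ito} to these three pairs. With $\psi_s:=\Psi*\rho_s$, we obtain
\[
\E\|\rho_t\|_{-2d}^2\le C\eta+\E\int_{t_1}^t\Big(I_s+2(\alpha_s-\beta_s(X_s))\cdot\nabla\psi_s(X_s)\Big)ds,
\]
where
\[
I:=\int\big(\hat\nu\Delta\psi+2\beta\cdot\nabla\psi\big)d\rho+\sum_\zeta\Big(\int\zeta\otimes\zeta:\nabla^2\psi\,d\rho+\|\mathrm{div}(\zeta\rho)\|_{-2d}^2\Big).
\]

Let $P:=(1-\Delta)^d$ and $g:=P^{-1}\rho$. Then $g\in H^2$, $\psi=P^{-1}g$, $\|g\|_0=\|\rho\|_{-2d}$, and $\int\phi\,d\rho=\la g,P\phi\ra_0$. Commuting the differential operator $P$ with the coefficients and integrating by parts, we find
\begin{align*}
\int\Delta\psi\,d\rho&=-\|\nabla g\|_0^2,\qquad\int\beta\cdot\nabla\psi\,d\rho\le C\|\beta\|_{C^{2d}}\|g\|_0\|g\|_1,\\
\int\zeta\otimes\zeta:\nabla^2\psi\,d\rho&\le-\|\zeta\cdot\nabla g\|_0^2+C\|\zeta\|_{C^{2d}}^2\|g\|_0\|g\|_1,\\
\|\mathrm{div}(\zeta\rho)\|_{-2d}&\le\|\zeta\cdot\nabla g\|_0+C\|\zeta\|_{C^{2d}}\|g\|_0 .
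\end{align*}
The terms $\|\zeta\cdot\nabla g\|_0^2$ cancel in $I$. By \eqref{sumf} and $\|\beta\|_{C^{2d}}\le C\|\beta\|_m\le C$,
\[
I\le-\gamma\|\nabla g\|_0^2+C\|g\|_0\|g\|_1\le C\|g\|_0^2 .
\]
Since also $\|\nabla\psi\|_\infty\le C\|g\|_0$, Gr\"onwall's inequality gives \eqref{fwd}.

\emph{Step 3. Equilibrium controls are close to the feedback.} Now let $(X,\alpha)$ be a $\delta$-equilibrium. Its energy is at most $A_K$. For $t_1\in[t_0,T]$, let $X'$ be the true particle that uses $\alpha$ before $t_1$ and the feedback $\beta$ afterwards; it exists by Lemma \ref{lem-sde}. Apply \eqref{verif} to $X$ and to $X'$, and use the $\delta$-optimality of $\alpha$. Since $R_t$ is $\cG_T$-measurable,
\begin{equation}\label{opt}
\begin{aligned}
\E\int_{t_1}^T\Lambda_t(X_t,\alpha_t)\,dt&\le-\E\int_{t_1}^T\!\!\int R_t\,d\rho_t\,dt+C\eta\\
&\le C\int_{t_1}^T\Delta_t^{1/2}\Big(\int_{t_1}^t\Delta_s\,ds+\eta\Big)^{1/2}dt+C\eta .
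\end{aligned}
\end{equation}
The second inequality follows from \eqref{LR} and \eqref{fwd}.

Let $D(t):=\eta+\int_t^T\Delta_s\,ds$, and take $t_1\le t_2\le\min(t_1+h,T)$. Split the last integral in \eqref{opt} at $t_2$ and use \eqref{LR}. This gives
\[
D(t_1)\le C\big(\sqrt h\,D(t_1)^{1/2}+D(t_2)^{1/2}\big)D(t_1)^{1/2}.
\]
If $C\sqrt h\le\frac12$, then $D(t_1)\le4C^2D(t_2)$. Starting from $D(T)=\eta$ and iterating at most $1+T/h$ times, we get
\begin{equation}\label{Dsmall}
\int_{t_0}^T\Delta_t\,dt\le C\eta,\qquad\E\int_{t_0}^T\Lambda_t(X_t,\alpha_t)\,dt\le C\eta,\qquad\E\int_{t_0}^T\|R_t\|_\infty\,dt\le C\sqrt\eta .
\end{equation}
For small $\eta$, this proves the first bound in (ii). The first bound in (iii) follows from \eqref{verif} with $X'=X$. For the second, use \eqref{verif} with $X'_{t_0}=x$ and $t_1=t_0$. Every control then costs at least $V(t_0,x,\cL_\xi)-C\sqrt\eta$, and the feedback $\beta$ costs at most $V(t_0,x,\cL_\xi)+C\sqrt\eta$.

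\emph{Step 4. The flow.} Consider the McKean--Vlasov equation
\begin{equation}\label{model}
d\bar Y_t=\fb\big(t,\bar Y_t,\cL^0(\bar Y_t)\big)dt+\sqrt{\hat\nu}\,dB_t+\sigma^\flat(t,\bar Y_t)\,dB^0_t .
\end{equation}
Its coefficients are $C$-Lipschitz. We define $\Phi_t(B^0)$ as the conditional law of its solution with initial law $\mu_0$.

Let $\bar Y$ solve \eqref{model} from $\xi$, and let $\bar\mu_t:=\cL^0(\bar Y_t)$. Coupling the two initial laws gives $\E\,W_1^2(\bar\mu_t,\Phi_t(B^0))\le C\delta$. Let $Y$ be the model particle started from $\xi$ with feedback $\beta$. By \eqref{fwd} with $t_1=t_0$, \eqref{Dsmall} and \eqref{interp},
\[
\E\,W_1^2\big(\mu_t,\cL^0(Y_t)\big)\le C\eta^{1/(2d)} .
\]
The processes $Y$ and $\bar Y$ have the same Lipschitz volatility, so
\[
\E|Y_t-\bar Y_t|^2\le C\int_{t_0}^t\Big(\E|Y_s-\bar Y_s|^2+\E\,W_1^2(\mu_s,\bar\mu_s)\Big)ds .
\]
Moreover $W_1(\mu_s,\bar\mu_s)\le W_1(\mu_s,\cL^0(Y_s))+\E^0|Y_s-\bar Y_s|$. By Gr\"onwall's inequality, $\E\,W_1^2(\mu_t,\Phi_t(B^0))\le C\eta^{1/(2d)}$.

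None of the constants $C$ depends on $M,\lambda,\tau$ or $\delta$. We may therefore choose $\eta$ at the outset so that all the errors are at most $\e$.
\end{proof}

\section{The global well-posedness}\label{s7}

We can now prove our main result.

\begin{thm}\label{thm-main}
Let $d\ge2$ and $n\ge1$. There is a dense $G_\delta$ subset $\Sigma\subset\Sigma_0$ of $\mathscr S$, depending only on $d,n,T,\varpi$, with the following property. Let $\sigma\in\Sigma$ and let $(\nu,H,G)$ satisfy Assumption \ref{assum}. Then there are Borel functions $V:\Theta\to\R$ and $\fb:\Theta\to\R^d$ such that, for all $t_0\in[0,T]$ and $\mu_0\in\cP_*$:
\begin{enumerate}
\item[(i)] An equilibrium from $(t_0,\mu_0)$ exists. There are Borel functions $\Phi_t$ of $B^0|_{[t_0,t]}$ such that every equilibrium from $(t_0,\mu_0)$, in any setting, satisfies $\mu_t=\Phi_t(B^0)$ a.s.\ for all $t$.
\item[(ii)] Every such equilibrium satisfies $\alpha_t=\fb(t,X_t,\mu_t)$, $dt\otimes d\PP$-a.e., and for all $t$,
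\[
V(t,X_t,\mu_t)=\E\Big[\int_t^TL(X_s,\mu_s,\alpha_s)\,ds+G(X_T,\mu_T)\,\Big|\,\cF_t\Big]\quad\text{a.s.}
\]
\item[(iii)] For every $x$, $V(t_0,x,\mu_0)=\inf_{\alpha'}J(x,\alpha';\mu)$. On each set $[0,T]\times\T^d\times\cP_K$, the function $V$ is continuous and is a uniform limit of functions given by Theorem \ref{thm-lip}.
\item[(iv)] Let $\Sigma_0\ni\sigma_N\to\sigma$, $0\le\nu_N\to\nu$, $\cP\ni\mu^N_0\to\mu_0$ and $\delta_N\to0$. If $\mu^N$ is the flow of any $\delta_N$-equilibrium from $(t_0,\mu^N_0)$ of the game with data $(\sigma_N,\nu_N,H,G)$, then
\[
\sup_t\E\,W_1\big(\mu^N_t,\Phi_t(B^0)\big)\to0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
For $k\in\mathbb N$, apply Theorem \ref{thm-stab} with $K=k$, with every smooth $\sigma^0$ and every $\e\le2^{-k}$. Let $\mathcal O_k$ be the union of the resulting open balls $\{\|\sigma-\sigma^*\|_\infty<\delta\}$. This set is open and dense. By Baire's theorem, $\Sigma:=\Sigma_0\cap\bigcap_k\mathcal O_k$ is a dense $G_\delta$ set.

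Fix $\sigma\in\Sigma$ and, for each $k$, one of these balls containing $\sigma$. For large $k$ we have $(\nu,H,G)\in\mathscr D_k$ and $\mu_0\in\cP_k$. Let $\delta^k,V^k,\fb^k,\Phi^k$ be the objects provided by Theorem \ref{thm-stab}. The functions $V^k$ and $\fb^k$ do not depend on $(t_0,\mu_0)$.

\emph{Step 1. Uniqueness and stability.} In a setting with $\cL_\xi=\mu_0$, let $(X^k,\alpha^k,\mu^k)$ solve the McKean--Vlasov equation with drift $\fb^k$ and coefficients $(\nu,\sigma)$. It is a $2^{-k}$-equilibrium. By Lemma \ref{lem-sde}, $\mu^k_t$ is a function of $B^0|_{[t_0,t]}$, and neither this function nor the cost $J^k:=J(\xi,\alpha^k;\mu^k)$ depends on the setting.

Fix $k$. For all large $l$, the triple $(X^l,\alpha^l,\mu^l)$ is a $\delta^k$-equilibrium, so $\sup_t\E\,W_1(\mu^l_t,\Phi^k_t(B^0))\le2^{-k}$. Hence $(\mu^l_t)_l$ is a Cauchy sequence. Its limit has the form $\Phi_t(B^0)$, and
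\[
\sup_t\E\,W_1\big(\Phi_t(B^0),\Phi^k_t(B^0)\big)\le2^{-k}.
\]
Theorem \ref{thm-stab}(ii) applies, for each large $k$, to every equilibrium. It also applies to the approximate equilibria in (iv) once $N$ is large. This proves the uniqueness in (i), as well as (iv).

\emph{Step 2. Existence.} Take the setting of Step 1 with $\mathbb G$ generated by $B^0$. The energies of the $\alpha^k$ are bounded and $\sigma$ is bounded. Hence the laws of $(B^0,B,\int_{t_0}^\cdot\alpha^k,X^k,\mu^k)$ are tight on the space of continuous paths. For the last component, note that the modulus of continuity of $\mu^k$ is at most the conditional mean of that of $X^k$.

Pass to a convergent subsequence, with limit $(B^0,B,\mathsf A,X,\mu)$. The path $\mathsf A$ has a derivative $\alpha$ of finite energy. Let $\mathbb F$ be the filtration generated by the limit, and $\mathbb G$ the one generated by $B^0$. Then $(B^0,B)$ is an $\mathbb F$-Brownian motion, so we have a setting with $\xi=X_{t_0}$. As $\sigma$ is bounded and continuous, the stochastic integrals converge \cite{KP}, and $X$ solves \eqref{state}.

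By Step 1, $\mu_t=\Phi_t(B^0)$. For bounded continuous $\phi,\psi$, the identity
\[
\E\big[\phi(X^k_t)\psi(B^0)\big]=\E\Big[\psi(B^0)\int\phi\,d\mu^k_t\Big]
\]
passes to the limit, so $\mu_t=\cL^0(X_t)$. The integrand $L$ is continuous, bounded below and convex in $a$. Skorokhod's representation, the lower semicontinuity of such integral functionals \cite{Io}, and Fatou's lemma give $J(\xi,\alpha;\mu)\le\liminf J^k$.

Finally, let $\alpha'$ be any control in the limit setting. Construct the $2^{-k}$-equilibria of Step 1 anew in this setting. Then $J^k\le J(\xi,\alpha';\mu^k)+2^{-k}$. By Step 1, \eqref{Lbounds} and dominated convergence, $J(\xi,\alpha';\mu^k)\to J(\xi,\alpha';\mu)$. Thus $\alpha$ is optimal.

\emph{Step 3. The feedback and the value.} Define $\fb:=\lim\fb^k$ and $V:=\lim V^k$ where these limits exist, and set them to $0$ elsewhere. The errors $2^{-k}$ in Theorem \ref{thm-stab}(ii) and (iii) are summable, so the corresponding convergences hold almost everywhere. This gives (ii). The last bound in Theorem \ref{thm-stab}(iii) holds uniformly on $[0,T]\times\T^d\times\cP_K$ for large $k$. Since each $V^k$ is continuous, this gives (iii).
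\end{proof}

With $\nu=0$ and $\sigma_N=\sigma$, part (iv) says that the viscous equilibria converge to the first order one. It also contains the convergence of the finite games.

Let $\nu=0$, and let $B^0$ be a Brownian motion in a filtration $\mathbb G$. Each of $N$ players starts from a point $x^{N,i}$, chooses a $\mathbb G$-progressive control $\alpha^i$, and moves according to \eqref{state}. Player $i$ pays $J(x^{N,i},\alpha^i;\mu^N)$, where $\mu^N_t:=\frac1N\sum_j\delta_{X^j_t}$. The controls form an open-loop $\delta$-Nash equilibrium if no player can gain more than $\delta$ by changing their own control alone.

\begin{cor}\label{cor-N}
Let $\sigma\in\Sigma$, let $(0,H,G)$ satisfy Assumption \ref{assum}, and suppose that $\mu^N_{t_0}\to\mu_0\in\cP_*$. If $\delta_N\to0$, then any open-loop $\delta_N$-Nash equilibria satisfy
\[
\sup_t\E\,W_1\big(\mu^N_t,\Phi_t(B^0)\big)\to0 .
\]
\end{cor}

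\begin{proof}
Adjoin an independent uniform index $\iota\in\{1,\dots,N\}$, known at time $t_0$, and an independent Brownian motion $B$. This gives a setting with $\xi=x^{N,\iota}$, in which $\cL^0(X^\iota_t)=\mu^N_t$.

Let $\alpha'$ be a control in this setting with energy at most $A_K$. Freezing $(\iota,B)$ turns it into a deviation of one player. Such a deviation changes $\mu^N_t$ by at most $C/N$ in $W_1$. Average the Nash inequalities over $(\iota,B)$ and use \eqref{Lbounds}. We find that $\alpha^\iota$ is a $(\delta_N+C/N)$-equilibrium, so Theorem \ref{thm-main}(iv) applies.
\end{proof}

\begin{rem}
(i) Approximate Nash equilibria as in Corollary \ref{cor-N} exist. Let all players use the controls generated by $\fb^k(t,X^i_t,\mu^N_t)$. Then $R=0$ in \eqref{verif}. Applying that identity with $X'_{t_0}=x^{N,i}$ shows that these controls form a $(2^{-k}+C/N)$-Nash equilibrium for large $N$.

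(ii) Constant volatilities, such as the one in \cite{GMMZ}, do not belong to $\Sigma$ when $\cP_*$ contains the Lebesgue measure. Take $\nu=0$, $t_0=0$, $\mu_0$ the Lebesgue measure, and
\[
H=\tfrac12|p|^2,\qquad G(x,\mu)=-\theta\int\cos(x_1-y_1)\,\mu(dy).
\]
Translation by $\sigma B^0$ removes the noise, and $\alpha=0$ is an equilibrium. For $a\in[\frac12,1]$, let $y^a(x)$ minimize $|y-x|^2/(2T)-\theta a\cos y_1$. The minimizer is unique for a.e.\ $x$, and $\cos y^a_1\ge1-\pi^2/(\theta T)$. If $\theta T\ge2\pi^2$, then $a\mapsto\int\cos y^a_1(x)\,dx$ maps $[\frac12,1]$ continuously into itself. A fixed point yields a second equilibrium.

(iii) The uniqueness in Theorem \ref{thm-main} concerns the flow, the feedback and the value. The equilibrium that we construct may use private randomization. We do not claim that the path $X$ is a function of $(\xi,B,B^0)$.
\end{rem}

\appendix
\section{Proof of Lemma \ref{lem-sde}}\label{app}

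If $\sigma$ is Lipschitz in $x$, the solution is obtained by Picard iteration, using $W_1(\cL^0(X_t),\cL^0(X'_t))\le\E^0|X_t-X'_t|$. When $b$ is deterministic and $X_{t_0}=\xi$, each iterate is an adapted function of $(\xi,B,B^0)$. Since $(\xi,B)$ is independent of $\cG_T$, the last two assertions follow in this case.

For $\sigma\in\Sigma_0$, take $\ell_k$-Lipschitz $\sigma_k$ with $\|\sigma-\sigma_k\|_\infty<e^{-k\ell_k^2}$, and let $X^k$ be the corresponding solutions. Let $X'$ solve the equation with any volatility $\sigma'\in\mathscr S$. Write
\[
\sigma'(X')-\sigma_k(X^k)=(\sigma'-\sigma_k)(X')+\sigma_k(X')-\sigma_k(X^k).
\]
The inequalities of Doob and Gr\"onwall give
\[
\E\sup_t|X'_t-X^k_t|^2\le Ce^{C\ell_k^2}\|\sigma'-\sigma_k\|_\infty^2,
\]
with $C$ independent of $k$. Taking $\sigma'=\sigma$ shows that every solution is the limit of the $X^k$, which gives uniqueness.

For existence, take two indices $k,k'$, labeled so that $\|\sigma-\sigma_{k'}\|_\infty\le\|\sigma-\sigma_k\|_\infty$. The choice $\sigma'=\sigma_{k'}$ gives
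\[
\E\sup_t|X^{k'}_t-X^k_t|^2\le4Ce^{(C-2k)\ell_k^2}.
\]
So $(X^k)$ is a Cauchy sequence. Its limit solves the equation because $\sigma$ is continuous, and the last two assertions pass to the limit. \qed

\end{document}
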